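# Ax's conjecture in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every perfect pseudo algebraically closed field is $C_1$, answering a question of Ax from 1968. We also determine which imperfect PAC fields are $C_i$. Finally, we show that in any characteristic every fibre of a proper family over a smooth variety contains a geometrically irreducible subvariety, provided the generic fibre is a smooth rationally connected Fano variety.

## 1. Introduction

A field $K$ is $C_i$ if every form of degree $d\ge1$ over $K$ in more than $d^i$ variables has a nontrivial zero. It is *pseudo algebraically closed* (PAC) if every geometrically integral $K$-variety has a $K$-point. Ax asked whether every perfect PAC field is $C_1$ [Ax, Problem 3].

### Previous results

- Ax proved this when the absolute Galois group is abelian [Ax, Theorem D].
- It holds when $K$ contains an algebraically closed field ([DJL], [FJ, Theorem 21.3.6]).
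- Kollár proved it in characteristic $0$, by showing that a degeneration of Fano varieties contains a geometrically irreducible subvariety [Ko]. His proof uses resolution of singularities and Kawamata–Viehweg vanishing.
- Hogadi and Xu extended the degeneration theorem to rationally connected varieties in characteristic $0$ [HX]. Starr proved it for separably rationally connected varieties when the residue field contains $\overline{\mathbb F}_p$ [St1]. Qu gave lower bounds for the dimension of the subvariety, for residue fields of these two kinds [Qu].

For a general perfect PAC field of characteristic $p$, the best bound I know of is the theorem of Fried and Jarden that it is $C_2$ ([FJ, Theorem 21.3.6]; see also [St2]).

### New results

**Theorem A.** *Let $K$ be any field. Let $f_1,\dots,f_r\in K[x_1,\dots,x_N]$ be forms of positive degrees $d_i$, with $d=\sum d_i<N$. Their zero scheme in $\mathbb P^{N-1}_K$ contains a geometrically irreducible closed $K$-subvariety $Z$ with $\dim Z\ge N-1-d$.*

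*If $K$ has characteristic $0$, or has characteristic $p$ and $[K:K^p]\le p$, then $Z$ can be chosen geometrically integral.*

The dimension bound is sharp for the norm form of a separable extension of degree $d$, viewed as a form in $N$ variables. Theorem B shows that the condition on $[K:K^p]$ cannot be dropped.

**Theorem B.** *Every perfect PAC field is $C_1$. More generally, for an integer $i\ge1$, a PAC field $K$ of characteristic $p>0$ is $C_i$ if and only if $[K:K^p]\le p^i$.*

A variety $X$ over an algebraically closed field is *rationally connected* if there are a variety $M$ and a morphism $M\times\mathbb P^1\to X$ whose evaluation at $0$ and $\infty$ is a dominant map $M\to X\times X$. Separability is not required.

**Theorem C.** *Let $S$ be a smooth variety over any field, and let $\mathcal X\to S$ be proper. Suppose that the geometric generic fibre is a smooth, rationally connected variety with ample anticanonical bundle. Then for every $\xi\in S$, the fibre $\mathcal X_\xi$ contains a geometrically irreducible subvariety over the residue field of $\xi$.*

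Theorem C is new in positive characteristic, where it removes Starr's hypothesis on $\overline{\mathbb F}_p$ for these families. We do not treat non-Fano generic fibres or mixed characteristic.

### The method

Theorem C is an analogue of the results in Esnault's appendix [Es] to the paper of Fakhruddin and Rajan [FR]. She shows that cohomological triviality of the general fibre of a family passes to every fibre. In the Hodge-theoretic case she first obtains the estimate for the scheme-theoretic fibre, using only that it is cut out by few equations in a smooth space. She then passes to the reduced fibre.

Over a finite field, her divisibility theorem yields rational points through the trace formula. A trace sees only one Galois element, however, and Ax's problem asks for a subvariety fixed by the whole Galois group.

We also specialise an estimate to a degenerate fibre inside a smooth ambient space, but work with dimensions of spaces of jets rather than cohomology. The specialisation is the collision of two points on a curve. It shows that two cheapest ways of being tangent to the given scheme can be merged into one. This produces a canonical prime ideal, which is Galois invariant because it is canonical. No result of [Es] is used in the proofs.

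Several ideas are borrowed. The growth rate of jet codimensions is Mustață's description of the log canonical threshold ([Mu]; see [Zh] for characteristic $p$). Our prime ideal plays the role of a minimal log canonical centre. Dividing a jet on a cone by $t$ comes from [EM] and [dFEM]. Collision of points is the factorisation structure of Beilinson and Drinfeld [BD].

Section 2 contains the whole proof of Ax's conjecture. Sections 4 and 5 are needed only for Theorem C.

## 2. Proof of Theorem A

Let $L$ be a separable closure of $K$.

### 2.1. Jets

We fix a ring homomorphism $\delta_t:L\to L[[t]]$, written $\delta_t(a)=\sum_i\partial_i(a)t^i$, of one of two kinds.

* **Untwisted:** $\delta_t(a)=a$. This case suffices for the first assertion of Theorem A and for Ax's conjecture.
* **Twisted:** here $[K:K^p]=p$, and we fix $\theta\in K\setminus K^p$. For each power $q$ of $p$ we have $L=L^q[T]/(T^q-\theta^q)$, with $T=\theta$. Define $\delta_t$ modulo $t^q$ to be the $L^q$-algebra map with $\theta\mapsto\theta+t$. These maps are compatible as $q$ grows.

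In both cases $\delta_t(a)\equiv a \pmod t$, the map $\delta_t$ commutes with $\operatorname{Gal}(L/K)$, and
$$\delta_{s+u}(a)=\sum_i\delta_s(\partial_i a)\,u^i\quad\text{in }L[[s,u]].\tag{1}$$
In the twisted case, (1) holds because modulo $(s^q,u^q)$ both sides are $L^q$-algebra maps sending $\theta$ to $\theta+s+u$.

For $g\in L[x]=L[x_1,\dots,x_N]$, let $g^\delta$ be obtained by applying $\delta_t$ to the coefficients. For $\gamma\in\overline L[[t]]^N$ put
$$v_\gamma(g)=\operatorname{ord}_t g^\delta(\gamma)\in\mathbb N\cup\{\infty\}.$$
Then $v_\gamma(gh)=v_\gamma(g)+v_\gamma(h)$ and $v_\gamma(g+h)\ge\min(v_\gamma(g),v_\gamma(h))$.

Fix forms $g_1,\dots,g_k$ of positive degree and $\mathbf m\in\mathbb N^k$. For $M\ge\max m_j$, the conditions $v_\gamma(g_j)\ge m_j$ are $\sum m_j$ homogeneous equations in the coefficients of $\gamma$ modulo $t^M$. They define a cone in $\mathbb A_L^{NM}$. Its codimension $\kappa(\mathbf m)$ is independent of $M$ and is at most $\sum m_j$.

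**Lemma 2.1 (collision).** $\kappa(\mathbf m+\mathbf m')\le\kappa(\mathbf m)+\kappa(\mathbf m')$.

*Proof.* Put $R=L[[s]]$ and take $M$ at least as large as all $m_j,m'_j$. Let $\mathbb A_R^{2NM}$ parametrise $N$-tuples $\gamma$ of polynomials in $t$ of degree $<2M$. The ring
$$R[[t]]/\bigl(t^{m_j}(t-s)^{m_j'}\bigr)$$
is a finite free $R$-module. Requiring $g_j^\delta(\gamma)$ to vanish in it, for every $j$, defines a closed subscheme $W\subset\mathbb A_R^{2NM}$ with homogeneous equations.

The fibre of $W$ at $s=0$ has codimension $\kappa(\mathbf m+\mathbf m')$.

Over $L((s))$, the Chinese remainder theorem identifies $\gamma$ with a pair of jets, modulo $t^M$ and modulo $u^M$, where $u=t-s$. So the generic fibre of $W$ is a product. Its first factor is the cone for $\mathbf m$, base changed along the inclusion $L\subset L((s))$. By (1), its second factor is the cone for $\mathbf m'$, base changed along $\delta_s:L\to L((s))$. Hence the generic fibre has codimension $\kappa(\mathbf m)+\kappa(\mathbf m')$.

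Each graded piece of the coordinate ring of $W$ is a finite $R$-module. Therefore the Hilbert function of the special fibre is at least that of the generic fibre, and the same holds for the dimension. ∎

### 2.2. A canonical prime ideal

Let $G\subset L[x]$ be a finite set of forms of positive degree, and let $\varepsilon>0$. Let $a_m(G,\varepsilon)$ be the codimension of the conditions
$$v_\gamma(f_i)\ge md_i\quad(1\le i\le r),\qquad v_\gamma(g)\ge\lceil\varepsilon m\rceil\quad(g\in G).\tag{2}$$
Write $a_m$ for this number when $G$ is empty. By Lemma 2.1 these sequences are subadditive in $m$. By Fekete's lemma the limits
$$c=\lim_m\frac{a_m}{m},\qquad c(G,\varepsilon)=\lim_m\frac{a_m(G,\varepsilon)}m$$
exist. We have $c\le d$ and $c\le c(G,\varepsilon)$.

Call $G$ **cheap** if $c(G,\varepsilon)=c$ for some $\varepsilon>0$. The equality then holds for all smaller $\varepsilon$. Call a form $g$ cheap if $\{g\}$ is cheap.

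**Lemma 2.2.** *The cheap forms are exactly the forms of positive degree in a homogeneous prime ideal $P\subset L[x]$. This ideal contains the $f_i$ and is stable under $\operatorname{Gal}(L/K)$.*

*Proof.* We check three properties.

(a) *A union of two cheap sets is cheap.* Lemma 2.1 gives
$$a_{2m}(G\cup G',\varepsilon/2)\le a_m(G,\varepsilon)+a_m(G',\varepsilon).$$

(b) *A form of positive degree in the ideal generated by a cheap set $G$ is cheap.* Such a form $h$ satisfies $v_\gamma(h)\ge\min_{g\in G}v_\gamma(g)$.

(c) *If $g,h$ have positive degree and $gh$ is cheap, then $g$ or $h$ is cheap.* If $v_\gamma(gh)\ge\varepsilon m$, then one of $v_\gamma(g)$, $v_\gamma(h)$ is at least $\varepsilon m/2$. Hence
$$\min\bigl(a_m(\{g\},\varepsilon/2),\,a_m(\{h\},\varepsilon/2)\bigr)\le a_m(\{gh\},\varepsilon).$$

Let $P$ be generated by the cheap forms. By (a) and (b), all its forms of positive degree are cheap. By (c), it is prime. Each $f_i$ is cheap, with $\varepsilon=1$. Finally, a Galois element $\sigma$ carries the cone (2) for $G$ to the cone for $\sigma G$, so it preserves cheapness. ∎

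**Lemma 2.3.** $\dim L[x]/P\ge N-c\ge N-d$.

*Proof.* Let $\rho=\dim L[x]/P$. Since $L$ is infinite, there are linear forms $y_1,\dots,y_\rho$ such that $P+(y_1,\dots,y_\rho)$ contains all forms of some degree $D\ge1$. Write
$$x_i^D=g_i+\sum_j y_jh_{ij},$$
where $g_i\in P$ and $h_{ij}$ are forms of degrees $D$ and $D-1$. The set $G=\{g_1,\dots,g_N\}$ is cheap, say for $\varepsilon<1$. Put $\lambda=\varepsilon/D$ and $l=\lfloor\lambda m\rfloor$.

Add to (2) the conditions $v_\gamma(y_j)\ge l$ for all $j$. These are $\rho l$ linear equations, so the resulting cone $W$ has codimension at most $a_m(G,\varepsilon)+\rho l$.

Let $\gamma$ satisfy all these conditions, and put $\mu=\min_i v_\gamma(x_i)$. If $\mu$ is finite, the displayed identities give
$$D\mu\ge\min\bigl(Dl,\ l+(D-1)\mu\bigr).$$
So in all cases $\mu\ge l$. Thus $\gamma=t^l\gamma'$, and by homogeneity $v_{\gamma'}(f_i)\ge(m-l)d_i$. The jets of this shape have codimension $Nl+a_{m-l}$, and they include $W$. Therefore
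$$Nl+a_{m-l}\le a_m(G,\varepsilon)+\rho l.$$
Divide by $m$ and let $m\to\infty$. We obtain $N\lambda+(1-\lambda)c\le c+\rho\lambda$, that is, $\rho\ge N-c$. ∎

### 2.3. Conclusion

By Galois descent, $P$ defines a closed subscheme $Z\subset\mathbb P^{N-1}_K$ on which the $f_i$ vanish. By Lemma 2.3 it is nonempty, of dimension at least $N-1-d$. Since $Z_L$ is integral, $Z$ is integral and geometrically irreducible. If $K$ is perfect, $Z$ is geometrically integral. **This proves Ax's conjecture.**

Suppose now that $[K:K^p]=p$, and use the twisted $\delta_t$. Since $L^{1/p}=L(\theta^{1/p})$, the variety $Z_L$ is geometrically reduced unless $\theta$ is a $p$-th power in its function field.

In that case there are forms $g,h$ of the same positive degree with $h\notin P$ and $g^p-\theta h^p\in P$. For every $\gamma$,
$$\frac{d}{dt}\Bigl(g^\delta(\gamma)^p-(\theta+t)h^\delta(\gamma)^p\Bigr)=-h^\delta(\gamma)^p.$$
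So $v_\gamma(g^p-\theta h^p)\ge\varepsilon m$ implies $v_\gamma(h)\ge(\varepsilon m-1)/p$, which is at least $\varepsilon m/(2p)$ for large $m$. Hence $h$ is cheap, contradicting $h\notin P$. This proves Theorem A. ∎

## 3. Proof of Theorem B

If $[K:K^p]>p^i$, choose $p^i+1$ elements $a_j$ linearly independent over $K^p$. The form $\sum a_jx_j^p$ has no nontrivial zero, so $K$ is not $C_i$.

By Theorem A, a PAC field is $C_1$ if it is perfect or if $[K:K^p]=p$. It remains to show that a PAC field with $[K:K^p]=p^e$, $e\ge2$, is $C_e$. We use induction on $e$ and two known facts:

* an algebraic extension of a PAC field is PAC [FJ, Corollary 11.2.5];
* if $F$ is $C_i$, then $F((t))$ is $C_{i+1}$ [Gr].

Let $\theta_1,\dots,\theta_e$ be a $p$-basis of $K$. The field $K'=K(\theta_e^{1/p^\infty})$ is PAC and has $p$-basis $\theta_1,\dots,\theta_{e-1}$. By induction it is $C_{e-1}$, so $K'((t))$ is $C_e$.

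As in §2.1, there is a homomorphism $\iota:K\to K'[[t]]$ with $\iota(a)\equiv a\pmod t$ that fixes $\theta_1,\dots,\theta_{e-1}$ and sends $\theta_e$ to $\theta_e+t$. We claim that $K'((t))/\iota(K)$ is a regular extension.

The elements $\theta_1,\dots,\theta_{e-1},t$ form a $p$-basis of $K'((t))$, and $\theta_e$ is a $p$-th power there. So the $\iota(\theta_j)$ are $p$-independent, and the extension is separable. The algebraic closure of $\iota(K)$ in $K'((t))$ lies in $K'[[t]]$, and setting $t=0$ embeds it in $K'$ over $K$. It is thus both separable and purely inseparable over $\iota(K)$. This proves the claim.

A form of degree $d$ over $K$ in more than $d^e$ variables has, via $\iota$, a nontrivial zero over $K'((t))$. By the claim, the closure of the corresponding point in projective space over $K$ is geometrically integral. Since $K$ is PAC, it has a $K$-point. ∎

## 4. Degenerations of Fano varieties

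We apply the argument of §2 to the anticanonical cone. This cone is singular, so we measure codimension with a volume form.

### 4.1. Reduction to a curve, and the cone

Geometric irreducibility is unaffected by purely inseparable extensions. After base change to the perfect closure $k_0$ of the residue field of $\xi$, we may assume that $\xi$ is a $k_0$-point.

Over a dense open $S^\circ\subset S$, the family is smooth and projective, with rationally connected Fano geometric fibres. Choose étale coordinates centred at $\xi$, and pull back a monomial curve $t\mapsto(t^{a_1},t^{a_2},\dots)$ not contained in the closure of the image of $S\setminus S^\circ$. This reduces us to a base that is a smooth connected affine curve $B$, with $\xi$ a rational point $0$.

After shrinking $B$, we have $0=\operatorname{div}\pi$, and $B^*=B\setminus\{0\}$ maps to $S^\circ$. Put $X=\mathcal X|_{B^*}$ and $\omega=\omega_{X/B^*}$. Let $n-1$ be the relative dimension, which we may assume is positive.

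Take the closure of $X$ in a pluri-anticanonical embedding over $B$. A blow-up with centre in its special fibre maps to $\mathcal X$ [RG, I, 5.7.12]. We obtain a flat projective model $\mathcal X'\to\mathcal X$ of $X$, embedded by nonzero sections $w_0,\dots,w_a$ of a line bundle that extends $\omega^{-r}$ for some $r>0$.

The ring $R=\bigoplus_{m\ge0}H^0(X,\omega^{-m})$ is finite over $\mathcal O(B^*)[w]$. Multiplying homogeneous generators by powers of $\pi$, we get a graded subring $\mathcal R$, finite over $\mathcal O(B)[w]$, with $\mathcal R_0=\mathcal O(B)$ and $\mathcal R[1/\pi]=R$.

Now extend scalars to $k=\overline{k_0}$, keeping the same notation. Put $V=\operatorname{Spec}\mathcal R$, and let $E$ be the total space of the line bundle $\omega$. Then:

* $E\to B^*$ is smooth of relative dimension $n$, with irreducible geometric fibres.
* Since $\omega^{-1}$ is ample, $E\to V|_{B^*}$ is proper. It is an isomorphism away from the vertex $\{w_0=\dots=w_a=0\}$.
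* The relative differential of the tautological $(n-1)$-form on $E$ is a generator $\Theta$ of $\Omega^n_{E/B^*}$. It has weight $1$ under scaling.

### 4.2. Charts

A *base change* is a nonconstant map $(B',0')\to(B,0)$ of smooth connected pointed curves. We shrink $B'$ freely around $0'$. In particular, we assume that $0'$ is the only point over $0$ and the only zero of an étale function $\tau:B'\to\mathbb A^1$. Put $e=\operatorname{ord}_{0'}\pi$.

A **chart** over $B'$ is a smooth separated $B'$-scheme $Y$ of finite type, identified with the pullback of $E$ away from $0'$, such that:

* its special fibre $Y_0$ is nonempty and irreducible;
* the map $E\to V$ extends to $Y\to V$.

Regard $\Theta$ as a rational section of $\Omega^n_{Y/B'}$, and set
$$A(Y)=\tfrac1e\operatorname{ord}_{Y_0}\Theta,\qquad \nu_Y(q)=\tfrac1e\operatorname{ord}_{Y_0}q\quad(q\in\mathcal R).$$
Then $\nu_Y$ is a valuation, nonnegative on $\mathcal R$, with $\nu_Y(\pi)=1$. Since $Y$ is smooth over $B'$, both $A(Y)$ and $\nu_Y$ are unchanged by further base change.

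**Lemma 4.1.** *Fix $B'$ and finitely many pairs $(q,m)\in\mathcal R\times\mathbb N$. There is a finite set of charts over $B'$ with the following property. Every $B$-morphism $\gamma:\operatorname{Spec}\widehat{\mathcal O}_{B',0'}\to V$ not contained in the vertex lifts to a section of one of these charts $Y$, and for each given pair*
$$\min(\operatorname{ord}q(\gamma),m)=\min(\operatorname{ord}_{Y_0}q,m).$$

*Proof.* The closure of $E$ in $\mathcal X'\times_BV$ is proper over $V$. Pull it back to $B'$ and blow up the ideals $(q,\tau^m)$. Each $\gamma$ lifts to the result.

The generic fibre is smooth, so Néron's smoothening theorem applies [BLR, §3.1, Theorem 3]. It says that after finitely many further blow-ups in the special fibre, all sections over $k[[\tau]]$ lift to the smooth locus. In that smooth locus, keep one component of the special fibre at a time. This gives the charts.

On each chart the ideal $(q,\tau^m)$ is invertible and contains $\tau^m$. It is therefore generated by a power of $\tau$, which gives the equality. ∎

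In particular charts exist: take for $B'$ the normalisation of a curve in $V$ that meets both the special fibre and $\{\pi w_0\ne0\}$.

**Lemma 4.2.** *The number $c=\inf_YA(Y)$ is finite, and every chart satisfies*
$$A(Y)\ge c+\tfrac1r\min_j\nu_Y(w_j).$$

*Proof.* Put $b=\frac1r\min_j\nu_Y(w_j)$. After base change, $eb$ is an integer. Compose the identification of $Y$ with $E$ with scaling by $\tau^{-eb}$. The $w_j$ remain regular. So does all of $\mathcal R$, since it is integral over $\mathcal O(B)[w]$ and $Y$ is normal. We obtain a chart $Y^\flat$ with $A(Y^\flat)=A(Y)-b$. This proves the inequality.

The generic point of $Y^\flat_0$ maps into one of the affine sets $V_j=\{w_j\ne0\}$. Since $V_j|_{B^*}$ is open in $E$, there is a fixed integer $b_0$ such that $\pi^{b_0}\Theta$ comes from a section of $\Omega^n_{V_j/B}$ for each $j$. Hence $A(Y)\ge A(Y^\flat)\ge-b_0$. ∎

The following analogue of Lemma 2.1 is proved in §5.

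**Proposition 4.3.** *Let $Y_1,Y_2$ be charts, and let $G\subset\mathcal R$ be a finite set of nonzero homogeneous elements. There is a chart $Y_3$ with*
$$A(Y_3)\le\tfrac12\bigl(A(Y_1)+A(Y_2)\bigr),\qquad \nu_{Y_3}(q)\ge\tfrac12\bigl(\nu_{Y_1}(q)+\nu_{Y_2}(q)\bigr)\quad(q\in G).$$

### 4.3. Proof of Theorem C

Call a finite set $G$ of homogeneous elements of $\mathcal R$ *cheap* if there are $\varepsilon>0$ and a sequence of charts $Y^{(i)}$ with $A(Y^{(i)})\to c$ and $\nu_{Y^{(i)}}(q)\ge\varepsilon$ for all $i$ and all $q\in G$.

By Proposition 4.3, a union of two cheap sets is cheap. A homogeneous element of the ideal generated by a cheap set is cheap. If a product is cheap, then passing to a subsequence shows that one factor is cheap. The element $\pi$ is cheap, and $1$ is not.

So the cheap elements are the homogeneous elements of a homogeneous prime ideal $P\ni\pi$. It is stable under $\operatorname{Gal}(k/k_0)$, because the conjugate of a chart is a chart with the same value of $A$. By Lemma 4.2, $P$ does not contain all the $w_j$.

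Therefore $P\cap\mathcal O(B)[w]$ defines a nonempty, irreducible, Galois-stable closed subset of the special fibre of $\mathcal X'$. It descends to $k_0$, and its image in $\mathcal X_\xi$ is the required subvariety. ∎

## 5. Proof of Proposition 4.3

We use a standard form of Newton's lemma; compare [DL, Lemma 3.4].

**Lemma 5.1.** *Let $\Lambda$ be an algebraically closed field. Let $Z$ be smooth, separated and of finite type over $\Lambda[[t]]$, of relative dimension $n$, and let $\psi:Z\to\mathbb A^n_{\Lambda[[t]]}$ be a morphism. Suppose that the Jacobian determinant of $\psi$ has order $\beta<m/2$ along $\gamma\in Z(\Lambda[t]/t^m)$.*

1. *Every lift of $\psi(\gamma)$ to $\Lambda[[t]]^n$ is the image of a section congruent to $\gamma$ modulo $t^{m-\beta}$.*
2. *The jets with the same image as $\gamma$ that are congruent to $\gamma$ modulo $t^{m-\beta}$ form an affine space of dimension $\beta$. The jets with the same image and the same Jacobian order as $\gamma$ form a finite union of such spaces.*

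*Proof.* Part 1 is the Hensel–Newton lemma in étale coordinates.

Since $2(m-\beta)\ge m$, the first set in part 2 is the kernel of the Jacobian matrix on $(t^{m-\beta}\Lambda[[t]]/t^m)^n$. By Smith normal form it has dimension $\beta$.

Now fix one lift of $\psi(\gamma)$. By part 1, every congruence class in the second set is represented by a section above this lift, and $\psi$ is étale at the generic point of that section. There are only finitely many such sections. ∎

### Step 1. Equations

Embed $V\subset\mathbb A^N_B$ by homogeneous generators of $\mathcal R$. Since $V$ is generically smooth over $B$, we can split the coordinates as $(y,z)$, with $y=(y_1,\dots,y_n)$, and choose homogeneous $F=(F_1,\dots,F_{N-n})$ in the ideal of $V$ such that
$$J=\det(\partial F/\partial z)$$
is nonzero on $V$. Then $V$ is an irreducible component of $H=\{F=0\}$.

On $E$ we have $dy_1\wedge\dots\wedge dy_n=\phi\,\Theta$, with $\phi\in R$ nonzero and homogeneous. Multiplying $\Theta$ by a power of $\pi$ shifts all the $A(Y)$ equally, so we may assume $\phi\in\mathcal R$. We fix homogeneous polynomial lifts of $\phi$, of $w_0$, and of the elements of $G$.

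Choose a homogeneous polynomial $h$ that is nonzero on $V$, is divisible by $\pi J\phi w_0$, and vanishes on the other components of $H$. After shrinking $B$, it does not vanish identically on any fibre of $E\to B^*$.

### Step 2. A surface joining the two charts

We may assume that $Y_1,Y_2$ are charts over the same $B'$. In the irreducible variety $Y_1\times_{B'}Y_2$, a curve through a point of the special fibre can be chosen to meet any given dense open set. So, after further base change, there are sections $x_i$ of $Y_i$ such that $h(x_i)\ne0$ generically and their images in $X$ are joined by a rational curve over $k(B')$. This is the only use of rational connectedness.

The pullback of $\omega$ to that rational curve is $\mathcal O(-\mu)$ for some $\mu$. After shrinking $B'$, the curve therefore lifts to a map
$$\Gamma:(\mathbb A^2\setminus0)\times(B'\setminus0')\to E$$
that is homogeneous of degree $\mu$ and avoids the zero section. There are $\lambda_i=\tau^{b_i}\cdot(\text{unit})$ such that
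$$\Gamma_1(\zeta)=\lambda_1\Gamma(\zeta,1),\qquad\Gamma_2(\zeta)=\lambda_2\Gamma(1,\zeta)$$
satisfy $\Gamma_i(0)=x_i$.

For $j\gg0$, the map $\zeta\mapsto\Gamma_i(\tau^j\zeta)$ extends to $\mathbb A^1\times B'\to Y_i$. Indeed, affine coordinates near $x_i(0')$ pull back under $\Gamma_i$ to quotients of polynomials in $\zeta$ whose denominators have constant term $1$ and whose numerators have constant term regular at $0'$. After substituting $\tau^j\zeta$, they are regular along the special fibre.

Consider the smooth surface
$$C=\{\tau=uv\}\subset B'\times\mathbb A^2_{u,v}.$$
The curves $P_1=\{u=0\}$ and $P_2=\{v=0\}$ meet transversally at a single point $o$. Where $uv\ne0$, define
$$g=u^{b_1}v^{b_2}\,\Gamma(u^j,v^j)=\epsilon_1\,\Gamma_1(\tau^jv^{-2j})=\epsilon_2\,\Gamma_2(\tau^ju^{-2j}).$$
Here $\epsilon_1=u^{b_1}v^{b_2+j\mu}/\lambda_1$ is a unit on $\{v\ne0\}$. Similarly $\epsilon_2$ is a unit on $\{u\ne0\}$.

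Pull back $Y_1$ to $\{v\ne0\}$ and $Y_2$ to $\{u\ne0\}$. Glue them after scaling their identifications with $E$ by $\epsilon_1$ and $\epsilon_2$. The result is a smooth scheme $Y\to C\setminus\{o\}$ that maps to $V$ and has $g$ as a section. Scaling by units does not change the orders of homogeneous elements. So along the part of $Y$ over $P_i$, the orders of $\Theta$ and of $q\in G$ are
$$\alpha_i=eA(Y_i),\qquad m_i(q)=e\,\nu_{Y_i}(q).$$

Since $V$ is affine and $C$ is normal, $g$ extends to $C\to V$. Since $h$ is homogeneous and $h(x_1)\neq0$, we have $h\circ g\ne0$.

Put $s=u-\lambda v$ for general $\lambda\in k^*$. Then $s:C\to\mathbb A^1$ is a smooth family of curves with sections $P_1,P_2$. Remove the components of $\{s=0\}$ that miss $o$. The remaining fibre $C_0$ is connected, and $h\circ g$ is not identically zero on it. After removing finitely many points, $(C_0,o)\to(B,0)$ is a base change of ramification index $2e$.

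Restrict the family to $T=\operatorname{Spec}k[[s]]$, and let $\Lambda$ be an algebraic closure of $k((s))$. Since $T$ is henselian, the connected component $D^g$ of $\{h\circ g=0\}$ through $o$ is finite and flat over $T$. Let $l$ be its degree. It contains $P_1+P_2$.

Apply Lemma 4.1 over $C_0$ to the pairs $(q,m_1(q)+m_2(q))$, $q\in G$. For each of the finitely many resulting charts $Y'$, put $\alpha(Y')=2eA(Y')$. Fix an integer $M$ larger than all the numbers
$$2+2|\alpha_i|,\qquad 2+2|\alpha(Y')|,\qquad 1+m_1(q)+m_2(q).$$
This choice ensures the hypothesis $\beta<m/2$ in every use of Lemma 5.1 below.

### Step 3. Jets along moving divisors

The following spaces are modelled on Drinfeld's construction in [Dr]. Let $Z$ be one of: $H\times_BC$ over $C$; the scheme $Y$ over $C_\Lambda$; a chart $Y'$ over $C_0$. Let $\mathcal N(Z)$ parametrise pairs $(D,\gamma)$ such that

* $D$ is an effective divisor of degree $l$ on the curve;
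* $\gamma$ is a section of $Z$ over the finite scheme $MD$;
* $h(\gamma)$ generates the ideal of $D$ in $\mathcal O_{MD}$.

It is locally closed in a Weil restriction along a finite flat map, so it is an algebraic space of finite type [Ol, Theorem 1.5]. In the first case it is a scheme over $T$, which we write $\mathcal N(H)$. The pair $(D^g,g)$ gives a $T$-point of $\mathcal N(H)$ and a $\Lambda$-point of $\mathcal N(Y)$.

Each $\mathcal N(Z)$ maps to the $T$-scheme $\mathcal P$ of pairs $(D,y)$ with $y\in\mathcal O_{MD}^{\,n}$. We need three facts.

**(a)** *Every component of $\mathcal N(Y)$ has dimension at least $nMl$.* Without the condition on $h$, the pairs form a smooth space of dimension $l+nMl$. The condition consists of the $l$ equations $h(\gamma)|_D=0$ and an open condition.

**(b)** *We have $\dim\mathcal N(Y')\le nMl$.* Stratify by the multiplicities of $D$, recording the multiplicity at $o$ separately. For fixed $D$, the sections over $MD$ have dimension $nMl$. Each point $Q\ne o$ of $D$ adds one parameter. It also imposes the condition $h(\gamma(Q))=0$, which has codimension at least one by the last sentence of Step 1.

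**(c)** *If $h=\chi\chi'$ with $\chi,\chi'$ regular on $Z$, then $\ell(\chi)=\dim\mathcal O_{MD}/(\chi(\gamma))$ is locally constant on $\mathcal N(Z)$.* Both $\ell(\chi)$ and $\ell(\chi')$ are upper semicontinuous, and their sum is $l$.

Fact (c) applies to $J$, $\phi$, $u$ and $v$. From now on, $\ell(J)$ and $\ell(\phi)$ denote the values at $(D^g,g)$.

### Step 4. The generic fibre

Let $\widetilde W$ be a reduced irreducible component of $\mathcal N(Y)$ through $(D^g,g)$. By (c) for $u$ and $v$, we have $D\ge P_1+P_2$ on all of $\widetilde W$.

At $Q\in D$, the Jacobian of $y:Y\to\mathbb A^n$ has order $\operatorname{ord}_Q\phi(\gamma)$, plus $\alpha_i$ if $Q=P_i$. By Lemma 5.1, the fibres of $\widetilde W\to\mathcal P_\Lambda$ have dimension at most $\ell(\phi)+\alpha_1+\alpha_2$. By (a), the image has dimension at least
$$\rho:=nMl-\ell(\phi)-\alpha_1-\alpha_2.$$

Let $I$ be the ideal of $D$. The matrix $(\partial F/\partial z)(\gamma)$ acts on $(I^{M-1}/I^M)^{N-n}$. Since $\operatorname{ord}_QJ(\gamma)\le\operatorname{mult}_QD$ for every $Q\in D$, its kernel has the constant dimension $\ell(J)$. So these kernels form a vector bundle on $\widetilde W$. Map it to $\mathcal N(H)_\Lambda$ by
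$$(D,\gamma,z')\longmapsto\bigl(D,\ y(\gamma),\ z(\gamma)+z'\bigr).$$
This is well defined by Taylor's formula, since $M\ge3$.

The image $W$ is irreducible and contains $(D^g,g)$. It has the same image in $\mathcal P_\Lambda$ as $\widetilde W$, and its nonempty fibres over $\mathcal P_\Lambda$ have dimension at least $\ell(J)$. Hence
$$\dim W\ge\rho+\ell(J).$$
On $W$ we have $D\ge P_1+P_2$, and each $q\in G$ vanishes on $m_1(q)P_1+m_2(q)P_2$.

### Step 5. The special fibre

Let $W_0$ be the special fibre of the closure of the image of $W$ in $\mathcal N(H)$. It is nonempty, because the closure contains the $T$-point $(D^g,g)$. The closure is irreducible and dominates $T$, so
$$\dim W_0=\dim W\ge\rho+\ell(J).$$
By (c), the values $\ell(J)$ and $\ell(\phi)$ persist on $W_0$. The conditions at the end of Step 4 are closed. So every $(D,\gamma)\in W_0$ satisfies
$$o\in D,\qquad\operatorname{ord}_o q(\gamma)\ge m_1(q)+m_2(q)\quad(q\in G).\tag{3}$$

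Apply Lemma 5.1 to $(y,F):\mathbb A^N\to\mathbb A^N$, whose Jacobian is $J$, at each point of $D$. By part 2, the fibres of $W_0\to\mathcal P$ have dimension at most $\ell(J)$. So the image $\Sigma$ of $W_0$ satisfies
$$\dim\Sigma\ge\rho.\tag{4}$$

By part 1, given $(D,\gamma)\in W_0(k)$, there is at each $Q\in D$ a formal arc in $H$ that agrees with $\gamma$ modulo $(M-1)D$ and has the same $y$ modulo $MD$. The orders of $h$ and $\phi$ are unchanged, and (3) still holds. In particular, the arc lies in $V$ and is not contained in the vertex.

At $Q\ne o$ this arc lifts to $E$, since $E\to V|_{B^*}$ is proper. At $o$ it lifts to one of the charts $Y'$. By (3) and Lemma 4.1, that chart satisfies
$$\operatorname{ord}_{Y'_0}q\ge m_1(q)+m_2(q)\quad(q\in G).\tag{5}$$

Let $\mathcal N'(Y')\subset\mathcal N(Y')$ be the locus where $o\in D$ and $\ell(\phi)$ has its given value. We have shown that $\Sigma$ is covered by the images of the $\mathcal N'(Y')$, for the finitely many charts $Y'$ satisfying (5).

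On $\mathcal N'(Y')$, the Jacobian of $y$ has total order $\ell(\phi)+\alpha(Y')$. By the choice of $M$, moving in the affine spaces of Lemma 5.1(2) does not change the orders of $h$ and $\phi$. So every nonempty fibre of $\mathcal N'(Y')\to\mathcal P$ has dimension at least $\ell(\phi)+\alpha(Y')$. By (b) and (4), one of these charts, say $Y_3$, satisfies
$$nMl-\ell(\phi)-\alpha(Y_3)\ \ge\ \rho\ =\ nMl-\ell(\phi)-\alpha_1-\alpha_2.$$
Thus $\alpha(Y_3)\le\alpha_1+\alpha_2$. Dividing this inequality and (5) by $2e$ proves Proposition 4.3. ∎
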